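\documentclass[11pt,reqno,oneside]{amsart}
\usepackage[a4paper, total={6in, 9in}]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{asm}{Assumption}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{{\mathbb{R}^n}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newcommand{\dif}[1]{\,\mathrm{d}{#1}}
\newcommand{\norm}[1]{\lVert #1 \rVert}

\title[Fixed angle scattering with a spherical interface]{Fixed angle inverse scattering for potentials with a spherical interface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
	We prove that one incident plane wave determines a compactly supported, piecewise smooth potential in $\Rn$, $n \geq 2$, whose singular support is a given sphere. The sphere may bound the support, or it may be arbitrarily small and lie anywhere, and the singularity may be of any finite order. No smallness, symmetry or sign condition is imposed. The same holds for one point source in $\R^3$. In particular, both problems become uniquely solvable on all of $C_c^\infty$ once a fixed perturbation, as small as we like in any $C^l$ norm, is added to the potential. The proof follows the waves reflected inside the sphere and inverts the resulting broken ray transform. Uniqueness for arbitrary smooth potentials, without the perturbation, is not settled here.
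\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

Let $n \geq 2$, fix a unit vector $\theta \in \Rn$, and write $\square = \partial_t^2 - \Delta$. For a bounded potential $q$ supported in a bounded smooth domain $\Omega$, consider
\begin{equation} \label{eq:plane}
	\left\{\begin{aligned}
		(\square + q(x)) U & = 0 && \text{in } \R^{1+n}, \\
		U & = \delta(t - \theta \cdot x) && \text{for } t \ll 0.
	\end{aligned}\right.
\end{equation}
The fixed angle inverse scattering problem asks whether the trace of $U$ on $\R \times \partial\Omega$ determines $q$. The point source problem asks the same question for
\begin{equation} \label{eq:point}
	\left\{\begin{aligned}
		(\square + q(x)) U & = \delta(t) \delta(x - x_*) && \text{in } \R^{1+3}, \\
		U & = 0 && \text{for } t < 0.
	\end{aligned}\right.
\end{equation}
Both problems are formally determined and of long standing, see \cite{RS1}.

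The main tool for problems with one measurement is the method of Bukhgeim and Klibanov \cite{BK}. It needs an initial state that vanishes nowhere, which excludes \eqref{eq:plane} and \eqref{eq:point}. Rakesh and Salo \cite{RS1} adapted it to impulsive waves at the price of a second measurement. They used two opposite plane waves, or a point source together with an incoming spherical wave. The second wave takes the place of a reflection in time. Ma \cite{Ma} removed the time reflection for the initial boundary value problem and proposed this as a step towards the case of one plane wave. That paper was the starting point of the present one.

For one plane wave, uniqueness is known for the zero potential \cite{BLM}, for generic potentials \cite{St}, for small potentials \cite{BCL}, and when the difference of the potentials is almost symmetric or horizontally controlled \cite{RS2}. The leading singularities of $q$ can also be recovered \cite{Ru}. The recent paper \cite{HZZZ} determines a convex support from two opposite directions. For one point source, uniqueness is known under angular control \cite{RSa}, and \cite{KLN} obtains stability for a model written in finite differences in time.

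We prove global uniqueness from one wave in an explicit class, in which the difference of two potentials can be any function in $C_c^\infty(\Rn)$. Let $B$ be an open ball with boundary $S$, and put
\[
\mathcal Q_B := \{ V + m \mathbf 1_B \,;\, V, m \in C_c^\infty(\Rn) \}.
\]
Complex values are allowed. Throughout, $q_j = V_j + m_j \mathbf 1_B \in \mathcal Q_B$ for $j = 1,2$, and $\Omega$ contains $\overline B$ and the supports of the $q_j$. The only hypothesis concerns one of the two potentials.

\begin{asm} \label{asm:sing}
	The singular support of $q_1$ is $S$. Equivalently, $m_1$ does not vanish to infinite order on any nonempty open subset of $S$.
\end{asm}

\begin{thm} \label{thm:plane}
	Let $q_1, q_2 \in \mathcal Q_B$, let Assumption \ref{asm:sing} hold, and let $U_1, U_2$ be the corresponding solutions of \eqref{eq:plane}. If $U_1 = U_2$ on $\R \times \partial\Omega$, then $q_1 = q_2$.
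\end{thm}

Two special cases are worth stating separately.

\begin{cor} \label{cor:two}
	Let $B = \{ |x - x_0| < r \}$, and let $\theta$ be any direction.
	\begin{enumerate}
		\item Every $q \in C^\infty(\overline B)$ with no zero on $S$, extended by zero, is determined in $C^\infty(\overline B)$ by its fixed angle data.
		\item For every $\varepsilon \neq 0$ and every integer $l \geq 0$, the map sending $V$ to the fixed angle data of $V + \varepsilon (r^2 - |x - x_0|^2)^l \mathbf 1_B$ is injective on $C_c^\infty(\Omega)$.
	\end{enumerate}
\end{cor}

\begin{rem}
	Only the interface is symmetric. The functions $V_j$ and $m_j$ are not, and the ball may lie inside the support of $V_j$, outside it, or partly in both.
\end{rem}

\begin{rem}
	For real potentials one may assume instead that the scattering amplitudes for the incident direction $\theta$ agree at all outgoing directions and all frequencies. Rellich's lemma and analytic continuation in the frequency then show that the Laplace transform of $U_1 - U_2$ vanishes outside a large ball.
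\end{rem}

The proof also covers \eqref{eq:point}, where the initial data vanish outside one point.

\begin{thm} \label{thm:point}
	Let $n = 3$ and $x_* \notin \overline B$. Let $q_1, q_2 \in \mathcal Q_B$, let Assumption \ref{asm:sing} hold, and let $U_1, U_2$ solve \eqref{eq:point}. If $U_1 - U_2 = 0$ on $\R \times \partial\Omega$, then $q_1 = q_2$.
\end{thm}

These theorems leave out the case $\varepsilon = 0$ of Corollary \ref{cor:two}(2), which is the classical question for $C_c^\infty$ potentials. They do have a consequence in the smooth class. Let $\mathcal R$ be the Fr\'echet space of real smooth functions on $\Rn$ that are supported in $\overline B$ and radial about its centre. Let $\mathcal G$ be the set of compactly supported functions that belong to some Gevrey class.

\begin{thm} \label{thm:smooth}
	There is a dense $G_\delta$ set of $\chi \in \mathcal R$ with the following property. If $V_1, V_2 \in \mathcal G$, and the solutions of \eqref{eq:plane} for $\chi + V_1$ and $\chi + V_2$ agree on $\R \times \partial\Omega$ for some $\Omega$ containing the supports, then $V_1 = V_2$.
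\end{thm}

When the potential is known outside $B$, a finite observation time leaves an ambiguity that decays faster than any power of that time.

\begin{thm} \label{thm:time}
	Let $q_1, q_2 \in \mathcal Q_B$ agree outside $B$, and let Assumption \ref{asm:sing} hold. There is $T_0 = T_0(B,\Omega) > 0$ such that, if the solutions of \eqref{eq:plane} agree on $(-\infty,T) \times \partial\Omega$ for some $T \geq T_0$, then for every integer $s \geq 1$,
	\[
	\norm{q_1 - q_2}_{L^2(B)} \leq C(s,B,\Omega) \, T^{-s/2} \norm{q_1 - q_2}_{C^s(\overline B)}.
	\]
\end{thm}

No Carleman estimate is used. Part of the incident wave is reflected inside $S$ again and again, as in the Debye series for a transparent sphere \cite{Nu}. Each reflection makes it smoother, but it never becomes smooth, and after each reflection part of it escapes and is observed. The reflected chords are dense among the chords that are coplanar with the axis of incidence. Comparing the first two terms of each escaping wave for $q_1$ and $q_2$, we find that at a point of $S$ the function $q_2 - q_1$ has the same integral over a half-line and over its mirror image. In each plane through the axis this forces $q_2 - q_1$ to be radial, and the direct wave then shows that it is zero.

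Several ingredients come from earlier work. Line integrals of a potential were extracted from high frequency waves by Rakesh and Symes \cite{RSy}, and integrals over reflected rays by Eskin \cite{Es}. We use the Gaussian beams of \cite{Ra}. Helin, Lassas and Oksanen \cite{HLO} encoded many rays in one measurement by designing a source with infinitely many singularities. Here the source is prescribed and the potential itself produces the singularities. Angular Fourier series for the Radon transform go back to Cormack \cite{Co}, and they were applied to broken rays in a disc by Ilmavirta \cite{Il}.

Section \ref{sec:prel} sets up the forward problems and computes how a beam is reflected at $S$. Section \ref{sec:rays} derives the half-line identity from the data. Theorems \ref{thm:plane} and \ref{thm:point} are proved in Section \ref{sec:uniq}, and Theorems \ref{thm:smooth} and \ref{thm:time} in Section \ref{sec:more}.

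\section{Preliminaries} \label{sec:prel}

After a translation and a dilation, $B$ is the unit ball centred at the origin. In the point source problem we write $x_* = -d\theta$ with $d > 1$. We fix $R$ such that $\{|x| < R\}$ contains $\overline\Omega$, and also $x_*$ in that problem. We put
\[
f := q_2 - q_1.
\]

\subsection{The forward problems}

We treat the two problems together. Let $H$ be the Heaviside function. For \eqref{eq:plane} choose any $t_* < -R$ and set
\[
\Gamma := \{ \theta \cdot x = t_* \}, \qquad W^0 := H(t - t_* - |\theta \cdot x - t_*|), \qquad \mathcal I(\phi) := \int_\Gamma \phi(t_*,x) \dif x.
\]
For \eqref{eq:point} set $t_* := 0$ and
\[
\Gamma := \{x_*\}, \qquad W^0 := \frac{H(t - |x - x_*|)}{4\pi |x - x_*|}, \qquad \mathcal I(\phi) := \phi(0,x_*).
\]
In both cases $\partial_t W^0$ is the incident wave in $\{|x| < R\}$, and $q W^0 \in L^\infty(\R; L^2(\Rn))$. Let $w \in C(\R; H^1) \cap C^1(\R; L^2)$ solve $(\square + q) w = -q W^0$ with $w = 0$ for $t < t_*$. Then $\partial_t w$ is the scattered wave, and it does not depend on the choice of $t_*$.

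We say that \emph{the data agree up to time} $T \leq \infty$ if $U_1 - U_2 = 0$ on $(-\infty,T) \times \partial\Omega$. Uniqueness for the exterior Dirichlet problem then gives
\begin{equation} \label{eq:ext}
	w_1 = w_2 \quad \text{in } (-\infty,T) \times (\Rn \setminus \overline\Omega).
\end{equation}

The function $W := W^0 + w$ is locally integrable and vanishes for $t < t_*$. Moreover, $(\square + q) W$ equals $2\delta(t - t_*) \delta(\theta \cdot x - t_*)$ in the first problem and $H(t) \delta(x - x_*)$ in the second. Therefore
\begin{equation} \label{eq:dual}
	\mathcal I(\phi) = \frac 1 2 \int W \, (\square + q) \phi, \qquad \text{respectively} \qquad \mathcal I(\phi) = -\int W \, \partial_t (\square + q) \phi.
\end{equation}
By mollification, \eqref{eq:dual} holds for every $\phi \in C_c^1(\R^{1+n})$ that is smooth up to $\R \times S$ from each side, because $\phi$ and $\partial_t \phi$ then have bounded second derivatives.

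\subsection{Gaussian beams}

Let $\gamma = \{(t, x_0 + t\omega)\}$ be a compact segment with $|\omega| = 1$, and let $q$ be smooth near it. Let $k \to +\infty$ be a parameter, and put $h := (\mathrm i k)^{-1}$.

A \emph{phase} along $\gamma$ is a smooth complex function $\varphi$ with the following properties. On $\gamma$ we have $\varphi = 0$ and $\mathrm d\varphi = \omega \cdot \mathrm dx - \mathrm dt$. Near $\gamma$ we have $\operatorname{Im} \varphi \geq C^{-1} \dist(\cdot,\gamma)^2$. Finally, $\varphi_t^2 - \nabla\varphi \cdot \nabla\varphi$ vanishes to infinite order on $\gamma$.

An \emph{amplitude} is a formal series $a = \sum_{\nu \geq 0} h^\nu a_\nu$ such that
\begin{equation} \label{eq:transp}
	P_\varphi^q a := (2 \mathcal L_\varphi + \square\varphi) a + h (\square + q) a = 0, \qquad \mathcal L_\varphi := \varphi_t \partial_t - \nabla\varphi \cdot \nabla,
\end{equation}
to infinite order on $\gamma$. We identify phases and amplitudes with their Taylor series on $\gamma$. We use two standard facts \cite{Ra}.

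\begin{enumerate}
	\item[\textbf{(G1)}] Let a hypersurface cross $\gamma$ transversally at one point. The Taylor series at that point of the restriction of $\varphi$ can be prescribed, provided that its terms of order at most one are as above and its Hessian has positive definite imaginary part. The Taylor series of the restrictions of the $a_\nu$ can be prescribed freely. These data determine $\varphi$ and $a$.
	\item[\textbf{(G2)}] After summing $a$ asymptotically and cutting it off near $\gamma$, the \emph{beam} $e^{\varphi/h} a$ satisfies $(\square + q)(e^{\varphi/h} a) = \mathcal O(k^{-\infty})$ with all derivatives. The beam itself is $\mathcal O(k^{-\infty})$ away from $\gamma$.
\end{enumerate}

Let $a^1, a^2$ be amplitudes for $q_1, q_2$ with the same phase. We call them \emph{matched} if, for some $\sigma$,
\[
a^j = h^\sigma a_\sigma + h^{\sigma+1} a^j_{\sigma+1} + \cdots, \qquad j = 1,2,
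\]
with a common $a_\sigma$ that has no zero on $\gamma$. The equation for $a_\sigma$ does not contain the potential, so it suffices to check this on one transversal hypersurface. The \emph{defect} of a matched pair is the function
\[
\lambda := (a^2_{\sigma+1} - a^1_{\sigma+1}) / a_\sigma \quad \text{on } \gamma.
\]
On $\gamma$ we have $\mathcal L_\varphi = -\mathrm d/\mathrm dt$. Subtracting the terms of order $h^{\sigma+1}$ in the two equations \eqref{eq:transp} therefore gives
\begin{equation} \label{eq:defect}
	\frac{\mathrm d\lambda}{\mathrm dt} = \frac 1 2 f.
\end{equation}

\subsection{Reflection at the interface}

Suppose that a beam $e^{\varphi/h} a$ reaches $S$ transversally at a point $y$, at time $t_0$. Let $\rho$ be the signed distance to $S$, increasing along the ray. Let $q^\pm$ be smooth extensions of $q \in \mathcal Q_B$ from the sides $\pm\rho > 0$, and put
\[
\mu_i := \partial_\rho^i (q^+ - q^-)|_{\rho = 0}, \qquad c := \partial_\rho \varphi|_{\rho = 0}.
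\]
Then $c = |\omega \cdot y| > 0$ at $(t_0,y)$. By \textbf{(G1)} there is a phase $\psi$ along the reflected ray with $\psi = \varphi$ on $\{\rho = 0\}$. The eikonal equation gives $\partial_\rho \psi = -c$ there. In this subsection all identities are identities of Taylor series at $(t_0,y)$.

\begin{lem} \label{lem:refl}
	Let $a = h^\sigma a_\sigma + \mathcal O(h^{\sigma+1})$. There are amplitudes $\tilde a$ for $(\varphi,q^+)$ and $b$ for $(\psi,q^-)$ such that $e^{\varphi/h} a + e^{\psi/h} b$ and $e^{\varphi/h} \tilde a$ have the same Cauchy data on $\{\rho = 0\}$. They have the following properties.
	\begin{enumerate}
		\item On $\{\rho = 0\}$ we have $\tilde a = a + \mathcal O(h^{\sigma+2})$.
		\item If $\mu_i = 0$ near $y$ for all $i < l$, then on $\{\rho = 0\}$,
		\[
		b = -\mu_l \Big( \frac{-h}{2c} \Big)^{l+2} h^\sigma a_\sigma + \mathcal O(h^{\sigma+l+3}).
		\]
		\item Let $\mu_i^j$ belong to $q_j$. Suppose that near $y$ we have $\mu_i^1 = \mu_i^2 = 0$ for $i < l$, and $\mu_l^1 = \mu_l^2 \neq 0$. If the incident amplitudes are matched, with defect $\lambda$ at $(t_0,y)$, then the reflected amplitudes are matched, and their defect at $(t_0,y)$ is
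		\[
		\lambda - \frac{\beta(y)}{2|\omega \cdot y|}, \qquad \beta := \frac{\mu_{l+1}^2 - \mu_{l+1}^1}{\mu_l^1}.
		\]
	\end{enumerate}
\end{lem}

\begin{proof}
	Write $\tilde a = a + g$, $P^+ := P_\varphi^{q^+}$ and $P^- := P_\psi^{q^-}$. Since $P_\varphi^{q^-} a = 0$, the requirements are
	\begin{equation} \label{eq:system}
		\left\{\begin{aligned}
			& P^+ g = F^+, \qquad P^- b = F^-, \\
			& g = b \quad \text{and} \quad 2cb = h \partial_\rho (b - g) \quad \text{on } \{\rho = 0\},
		\end{aligned}\right.
	\end{equation}
	with $F^+ = -h (q^+ - q^-) a$ and $F^- = 0$.

	We solve \eqref{eq:system} for general $F^\pm$. We work with formal power series in $(h,\rho)$ whose coefficients are Taylor series on $\R \times S$, and we give $h^\nu \rho^i$ the degree $\nu + i$. In normal coordinates,
	\[
	P^\pm = -(h \partial_\rho \pm 2c) \partial_\rho + E^\pm.
	\]
	The first term lowers the degree by one, and $E^\pm$ does not lower it. The operator $h \partial_\rho$ is nilpotent on the terms of any fixed degree, so $h \partial_\rho \pm 2c$ is invertible on them.

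	Suppose that $g$ and $b$ are known below some degree. Then the first line of \eqref{eq:system} determines the $\rho$-derivatives of their terms of that degree, and the second line determines the values of those terms at $\rho = 0$. Hence \eqref{eq:system} has exactly one solution. If $F^\pm$ start in degree $D$, then $g$ and $b$ have no terms below degree $D + 1$, and their terms of degree $D+1$ depend linearly on the terms of $F^\pm$ of degree $D$.

	Suppose the latter terms are $F^- = 0$ and $F^+ = -\zeta h^{\nu+1} \rho^i / i!$. In the lowest degree we obtain $\partial_\rho b = 0$ and
	\[
	\partial_\rho g|_{\rho = 0} = \zeta h^{\nu+1} (-h)^i (2c)^{-i-1}.
	\]
	The boundary condition then gives
	\begin{equation} \label{eq:lowest}
		b|_{\rho = 0} = -\zeta h^\nu \Big( \frac{-h}{2c} \Big)^{i+2} + \text{terms of higher degree}.
	\end{equation}
	For our $F^+$ we have $D \geq \sigma + 1$, which proves (1). Taking $\nu = \sigma$, $i = l$ and $\zeta = \mu_l a_\sigma$ proves (2).

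	In (3), the reflected amplitudes are matched by (2). The differences $g^2 - g^1$ and $b^2 - b^1$ solve \eqref{eq:system} for $q_1$ with
	\begin{align*}
		F^+ & = -h (q_1^+ - q_1^-)(a^2 - a^1) - h (f^+ - f^-) a^2 - h f^+ g^2, \\
		F^- & = -h f^- b^2.
	\end{align*}
	The terms containing $g^2$ and $b^2$ have degree at least $\sigma + l + 3$. The lowest degree present is $\sigma + l + 2$, and the part of $F^+$ of that degree is
	\[
	-\mu_l^1 (a^2_{\sigma+1} - a^1_{\sigma+1}) \, h^{\sigma+2} \frac{\rho^l}{l!} - (\mu^2_{l+1} - \mu^1_{l+1}) a_\sigma \, h^{\sigma+1} \frac{\rho^{l+1}}{(l+1)!}.
	\]
	Apply \eqref{eq:lowest} to both terms and divide by the leading term in (2). At $(t_0,y)$ the quotient is $h(\lambda - \beta/(2c))$, as claimed.
\end{proof}

\section{Broken ray identities} \label{sec:rays}

\subsection{The reflected rays}

The incident rays are the lines with direction $\theta$, or the half-lines issuing from $x_*$. Put $\tau(x) := \theta \cdot x$ in the first case and $\tau(x) := |x - x_*|$ in the second. An incident ray passes through its point $x$ at time $\tau(x)$.

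Let $e \perp \theta$ be a unit vector, let $\alpha \in (0,\pi/2)$, and write $y(\vartheta) := e \cos\vartheta + \theta \sin\vartheta$. Take the incident ray in the plane of $e$ and $\theta$ that passes the origin at distance $\cos\alpha$, on the side of $e$. It enters $B$ at a point $y_0$ and meets $S$ again at a point $y_1$. Continue this chord in both directions as a billiard trajectory of unit speed. The vertices are
\begin{equation} \label{eq:vertices}
	y_i = y\big( (2i - 1)\alpha - \kappa(\alpha) \big), \qquad i \in \mathbb Z.
\end{equation}
Here $\kappa = 0$ for the plane wave, and $\kappa(\alpha) = \arcsin(d^{-1} \cos\alpha)$ for the point source. In both cases $\kappa' \leq 0$. Let $t_i$ be the time at which $y_i$ is reached, and let $\omega_i$ be the direction from $y_i$ to $y_{i+1}$. Every chord has length $2\sin\alpha$, and $\omega_{i-1} \cdot y_i = \sin\alpha$.

For $N \geq 0$, let $\gamma_N$ be the path that starts on $\Gamma$, follows the incident ray, is reflected at $y_1, \dots, y_N$, and then goes to infinity in the direction $\omega_N$. It leaves $B$ at $y_{N+1}$. We consider only paths that satisfy
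\begin{equation} \label{eq:time}
	2(N+1) \sin\alpha + 2R + 3 < T.
\end{equation}

We now send a beam backwards along $\gamma_N$, applying Section \ref{sec:prel} with time reversed. The beam starts at time $t_+ := t_{N+1} + R + 3$. Since $t_0 < R$, condition \eqref{eq:time} gives $t_+ < T$. On $\{t = t_+\}$ we take the amplitude $1$ and the same phase for both potentials. Whenever a beam reaches $S$, we split it by Lemma \ref{lem:refl}. Only finitely many splittings occur down to time $t_* - 1$, and the phases do not depend on the potential.

One sequence of beams follows $\gamma_N$ all the way to $\Gamma$. It is transmitted at $y_{N+1}$, reflected at $y_N, \dots, y_1$, and transmitted at $y_0$. Let $A^j$ be the amplitude of its last beam for the potential $q_j$, and let $X_*$ be the point of spacetime at which $\gamma_N$ starts.

\begin{lem} \label{lem:compare}
	Let the data agree up to time $T$, and assume \eqref{eq:time}. The time $t_*$ can be chosen so that the following hold.
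	\begin{enumerate}
		\item If $A^j = h^\sigma A^j_\sigma + \mathcal O(h^{\sigma+1})$ for $j = 1,2$, then $A^1_\sigma(X_*) = A^2_\sigma(X_*)$.
		\item If $A^1$ and $A^2$ are matched, their defect vanishes at $X_*$.
	\end{enumerate}
	For $T = \infty$, the same is true of the single beam along an incident ray that misses $\overline B$.
\end{lem}

\begin{proof}
	Multiply each beam by the indicator function of the side of $S$ on which its segment lies, and add the results. By Lemma \ref{lem:refl}, the jumps of the sum and of its normal derivative across $\R \times S$ are $\mathcal O(k^{-\infty})$ with all derivatives. We remove them by a correction of the same size on one side. This gives a $C^1$ function $\phi_j$, smooth up to $\R \times S$ from each side, such that $(\square + q_j) \phi_j$ and its time derivative are uniformly $\mathcal O(k^{-\infty})$.

	Let $\eta \in C_c^\infty((t_* - 1, t_+))$ equal $1$ on $[t_* - \frac 1 2, t_+ - 1]$, and apply \eqref{eq:dual} to $\eta(t) \phi_j$. For $t < t_*$ we have $W_j = 0$. For $t_+ - 1 \leq t \leq t_+$, the functions $\phi_1, \phi_2$ agree modulo $\mathcal O(k^{-\infty})$ and are concentrated in $\{|x| > R\}$, where $W_1 = W_2$ by \eqref{eq:ext}. Hence
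	\begin{equation} \label{eq:II}
		\mathcal I(\phi_1) - \mathcal I(\phi_2) = \mathcal O(k^{-\infty}).
	\end{equation}

	We next show that only the last beam along $\gamma_N$ contributes to $\mathcal I(\phi_j)$. The beams inside $B$ stay away from $\Gamma$. The other beams that can be outside $B$ at time $t_*$ lie on the half-lines
	\[
	x = y_i + (t - t_i) \omega_i, \qquad t \leq t_i, \qquad i \leq N + 1, \ i \neq 0.
	\]
	Along the billiard trajectory, $t - \tau(x)$ is nondecreasing. It vanishes on the chord $y_0 y_1$ and is strictly increasing on the two adjacent chords. Thus $t_i \neq \tau(y_i)$ for $i \neq 0,1$. Also $\omega_1 \neq \omega_0$.

	For the point source, it follows that none of these half-lines is at $x_*$ at time $0$. For the plane wave, it follows that $t - \theta \cdot x$ is a nonzero affine function of $t$ on each of them. We then choose $t_* < -R$ outside the countable set of zeros of these functions.

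	For the point source, $\mathcal I(\phi_j)$ therefore has the asymptotic expansion $A^j(X_*)$. For the plane wave, the ray is normal to $\Gamma$. So the restriction of the phase to $\{t_*\} \times \Gamma$ has a critical point at $X_*$, and its Hessian there has positive definite imaginary part. The method of stationary phase \cite[Theorem 7.7.5]{Ho} gives
	\[
	\mathcal I(\phi_j) = C k^{-(n-1)/2} h^\sigma \big[ A^j_\sigma + h (A^j_{\sigma+1} + \mathcal M A^j_\sigma) + \mathcal O(h^2) \big](X_*).
	\]
	The constant $C \neq 0$ and the differential operator $\mathcal M$ depend only on the phase. In both cases, (1) and (2) now follow from \eqref{eq:II}. For a ray that misses $\overline B$ the argument is the same, with no splitting.
\end{proof}

\subsection{The half-line identity}

For a point $y$ and a unit vector $\omega$ define
\[
\mathcal D f(y,\omega) := \int_0^\infty f(y + s\omega) \dif s.
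\]
This function is continuous, because $f$ is bounded, compactly supported and continuous off $S$, and a line meets $S$ at most twice. For $y \in S$, let $\omega' := \omega - 2(\omega \cdot y) y$ be the reflected direction. Let $\mathcal Z_T$ be the set of pairs $(y_N,\omega_{N-1})$, taken over all $e$, $\alpha$ and $N \geq 1$ that satisfy \eqref{eq:time}.

\begin{prop} \label{prop:identity}
	Let Assumption \ref{asm:sing} hold, and let the data agree up to a time $T \geq 2R + 15$. Then $f$ is continuous across $S$, and
	\begin{equation} \label{eq:identity}
		\mathcal D f(y,\omega) = \mathcal D f(y,\omega') \qquad \text{for all } (y,\omega) \in \mathcal Z_T.
	\end{equation}
	If $T = \infty$, then in addition $f$ has integral zero over every incident ray.
\end{prop}

\begin{proof}
	\emph{Step 1: a dense set of rays.} All reflections on $\gamma_N$ take place from the inside, so the relevant jumps are $\mu_i^j = -\partial_r^i m_j|_S$. Let $l_j(y)$ be the least $i$ with $\mu_i^j(y) \neq 0$, and put $l_j(y) = \infty$ if there is none. This function is upper semicontinuous. So it is constant near any point at which it attains its minimum over an open set. Consequently the set $G \subset S$ on which both $l_1$ and $l_2$ are locally constant is open and dense. By Assumption \ref{asm:sing}, $l_1 < \infty$ on $G$.

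	Call $(e,\alpha)$ \emph{admissible} if $y_i \in G$ for all $i \geq 1$. By \eqref{eq:vertices}, for each $i \geq 1$ the map $(e,\alpha) \mapsto y_i$ is a local diffeomorphism, except at finitely many values of $\alpha$. Baire's theorem shows that the admissible pairs are dense.

	Let $N \geq 3$. As $\alpha$ runs through $(0, 2\pi/(2N-1)]$, the vertex $y_N$ covers the whole great circle in the plane of $e$ and $\theta$. Also $2(N+1)\alpha < 11$, so \eqref{eq:time} holds. Thus
	\begin{equation} \label{eq:glance}
		\text{every $y \in S$ occurs in pairs $(y,\omega) \in \mathcal Z_T$ with $\omega \cdot y$ arbitrarily small.}
	\end{equation}

	\emph{Step 2: the leading term.} Let $(e,\alpha)$ be admissible, assume \eqref{eq:time}, and put $\sigma_j := \sum_{i=1}^N (l_j(y_i) + 2)$. If $\sigma_j = \infty$, then $A^j = 0$ by Lemma \ref{lem:refl}(2). Otherwise, parts (1) and (2) of that lemma show that $A^j$ starts with the power $h^{\sigma_j}$, and that its leading coefficient at $X_*$ is
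	\[
	C_N \prod_{i=1}^N (-2\sin\alpha)^{-l_j(y_i) - 2} \, \mu^j_{l_j(y_i)}(y_i) \neq 0.
	\]
	Here $C_N \neq 0$ depends only on $N$ and the phases.

	We have $\sigma_1 < \infty$. Lemma \ref{lem:compare}(1), with $\sigma = \min\{\sigma_1,\sigma_2\}$, shows that $\sigma_1 = \sigma_2$ and that the two products are equal. Comparing the results for $N$ and $N - 1$, we obtain
	\[
	l_1 = l_2 =: l, \qquad \mu_l^1 = \mu_l^2 \qquad \text{at } y_N.
	\]
	By Step 1 these points $y_N$ are dense in $S$, so both equalities hold throughout $G$. In particular $\mu_0^1 = \mu_0^2$ on $G$, hence on $S$, and $f$ is continuous.

	\emph{Step 3: the second term.} Lemma \ref{lem:refl}(3) now applies at every point of $G$, and $\beta$ is continuous on $G$. For admissible $(e,\alpha)$, the amplitudes are matched along all of $\gamma_N$. Their defect is zero at time $t_+$. It changes along the segments according to \eqref{eq:defect}, and at the reflections according to Lemma \ref{lem:refl}(3). It does not change at the two transmissions, by Lemma \ref{lem:refl}(1). It is zero at $X_*$ by Lemma \ref{lem:compare}(2). Therefore
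	\begin{equation} \label{eq:broken}
		\int_{\gamma_N} f \dif s = \frac 1 {\sin\alpha} \sum_{i=1}^N \beta(y_i).
	\end{equation}
	The paths $\gamma_N$ and $\gamma_{N-1}$ coincide up to $y_N$. Subtracting the two identities, we get
	\begin{equation} \label{eq:beta}
		\mathcal D f(y,\omega') - \mathcal D f(y,\omega) = \frac{\beta(y)}{\omega \cdot y}
	\end{equation}
	for $(y,\omega) = (y_N,\omega_{N-1})$. By continuity, \eqref{eq:beta} holds for all $(y,\omega) \in \mathcal Z_T$ with $y \in G$. Its left side is bounded, so \eqref{eq:glance} forces $\beta = 0$ on $G$. This proves \eqref{eq:identity} for admissible $(e,\alpha)$, and then on all of $\mathcal Z_T$ by continuity.

	Finally let $T = \infty$. The case $N = 0$ of \eqref{eq:broken} gives the last assertion for admissible rays. For rays that miss $\overline B$ it follows from \eqref{eq:defect} and Lemma \ref{lem:compare}. These two families together are dense among the incident rays.
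\end{proof}

\section{Unique recovery} \label{sec:uniq}

It remains to solve a problem of integral geometry in the plane, which we identify with $\mathbb C$.

\begin{lem} \label{lem:planar}
	Let $f$ be a compactly supported continuous function on $\mathbb C$. If
	\[
	\mathcal D f(y,\omega) = \mathcal D f(y,\omega') \qquad \text{whenever } |y| = |\omega| = 1,
	\]
	then $f$ is radial.
\end{lem}

\begin{proof}
	The hypothesis is linear and invariant under rotations, so it holds for every angular Fourier component of $f$. It is also invariant under $x \mapsto \bar x$. We may therefore assume that $f(re^{\mathrm i\vartheta}) = g(r) e^{\mathrm i \ell \vartheta}$ with $\ell \geq 1$, and we have to prove that $f = 0$. We show that $f$ has integral zero over every line.

	\emph{Lines that meet the disc.} The integral over the line through $y$ with direction $\omega$ is $\mathcal D f(y,\omega) + \mathcal D f(y,-\omega)$. By hypothesis it equals the integral over the reflected line. If the line has distance $\cos\alpha$ from the origin, the reflected line is its rotation through the angle $\pm 2\alpha$. This rotation multiplies the integral by $e^{\pm 2\mathrm i \ell\alpha}$. So the integral is zero except possibly for finitely many $\alpha$, and then for all $\alpha$ by continuity.

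	\emph{Lines that miss the disc.} Using the hypothesis once more, we get
	\[
	\mathcal D f(y,\omega) + \mathcal D f(y,-\omega') = \mathcal D f(y,\omega) + \mathcal D f(y,-\omega) = 0.
	\]
	Take $y = 1$, and let $\omega$ point out of the disc along a line at distance $p \in (0,1)$ from the origin. Then $-\omega' = \bar\omega$, and both half-lines lie outside the disc. Their points of modulus $r$ have the arguments $\pm(\arccos(p/r) - \arccos p)$. Hence
	\begin{equation} \label{eq:vline}
		\int_1^\infty g(r) \cos\Big( \ell \arccos\frac p r - \ell \arccos p \Big) \frac{r \dif r}{\sqrt{r^2 - p^2}} = 0.
	\end{equation}
	Let $\mathsf T$ and $\mathsf U$ be the Chebyshev polynomials defined by $\mathsf T(\cos u) = \cos \ell u$ and $\mathsf U(\cos u) \sin u = \sin \ell u$. Expanding the cosine turns \eqref{eq:vline} into
	\begin{equation} \label{eq:cheb}
		\mathsf T(p) \int_1^\infty g(r) \mathsf T\Big(\frac p r\Big) \frac{r \dif r}{\sqrt{r^2 - p^2}} + \sqrt{1 - p^2} \; \mathsf U(p) \int_1^\infty g(r) \mathsf U\Big(\frac p r\Big) \dif r = 0.
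	\end{equation}
	The last integral is a polynomial in $p$. With principal square roots, the left side of \eqref{eq:cheb} is holomorphic in $\{\operatorname{Re} p > 0\} \setminus [1,\infty)$, so it vanishes in that domain.

	Fix $p > 1$ and add the two limits of \eqref{eq:cheb} at $p \pm \mathrm i 0$. The limits can be taken under the integral sign, since the integrand is dominated by $C|r - p|^{-1/2}$ on the support of $g$. The two values of $\sqrt{1 - p^2}$ cancel, and so do the two values of $(r^2 - p^2)^{-1/2}$ for $r < p$. As $\mathsf T(p) > 0$, we are left with
	\[
	2 \int_p^\infty g(r) \mathsf T\Big(\frac p r\Big) \frac{r \dif r}{\sqrt{r^2 - p^2}} = 0.
	\]
	The left side is the integral of $f$ over the line $\{\operatorname{Re} x = p\}$. Rotating this line only multiplies the integral by a constant.

	The Radon transform of $f$ thus vanishes, and $f = 0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:plane} and \ref{thm:point}]
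	Fix a unit vector $e \perp \theta$, and let $\Pi$ be the plane spanned by $e$ and $\theta$. By \eqref{eq:vertices}, the vertex $y_N$ goes at least once round $S \cap \Pi$ when $\alpha$ increases by $2\pi/(2N-1)$. Let $N \to \infty$, and use both $e$ and $-e$. We see that the closure of $\mathcal Z_\infty$ contains every pair of unit vectors $y, \omega \in \Pi$ with $\omega \cdot y \geq 0$.

	The identity \eqref{eq:identity} is symmetric in $\omega$ and $\omega'$, so it holds for all unit vectors $y, \omega \in \Pi$. By Lemma \ref{lem:planar}, we have $f(x) = g(|x|)$ on $\Pi$ for some continuous $g$. By Proposition \ref{prop:identity}, $f$ has integral zero over every incident ray.

	For the plane wave, every line in $\Pi$ is a rotation of an incident ray. So the Radon transform of $f|_\Pi$ vanishes, and $f = 0$ on $\Pi$.

	For the point source, the rays that move away from the origin give
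	\[
	\int_d^\infty g(r) \frac{r \dif r}{\sqrt{r^2 - p^2}} = 0, \qquad 0 \leq p < d.
	\]
	Expanding in powers of $p$, we get $\int_d^\infty g(r) r^{-2i} \dif r = 0$ for all $i \geq 0$. The Weierstrass theorem gives $g = 0$ on $[d,\infty)$. A line in $\Pi$ at distance less than $d$ from the origin is a rotation of a line through $x_*$, and that line is the union of two incident rays. So again the Radon transform of $f|_\Pi$ vanishes, and $f = 0$ on $\Pi$.

	The planes $\Pi$ cover $\Rn$, and therefore $q_1 = q_2$.
\end{proof}

\section{Smooth potentials and finite time} \label{sec:more}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
	For an integer $i \geq 1$, let $\mathcal K_i$ be the set of smooth $V$ supported in $\{|x| \leq i\}$ such that
	\[
	|\partial^\nu V| \leq i^{|\nu|+1} (|\nu|!)^i \qquad \text{for all multi-indices } \nu.
	\]
	These sets are compact in the uniform norm, they increase with $i$, and their union is $\mathcal G$.

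	Let $\mathcal B_i$ be the set of continuous $\chi$ supported in $\overline B$ for which there are $V_1, V_2 \in \mathcal K_i$ with the following two properties. First, $\norm{V_1 - V_2}_{L^\infty} \geq 1/i$. Second, the waves for $\chi + V_1$ and $\chi + V_2$ agree in $\R \times \{|x| > i + 1\}$. By the energy estimate, $w$ depends continuously on $q \in L^\infty$, locally uniformly in time. Since $\mathcal K_i$ is compact, $\mathcal B_i$ is closed in the uniform norm. Thus $\mathcal R \setminus \mathcal B_i$ is open in $\mathcal R$.

	Let $\chi_0 \in \mathcal R$, let $l \geq 0$, and let $\varepsilon > 0$. By Theorem \ref{thm:plane},
	\[
	\chi_1 := \chi_0 + \varepsilon (1 - |x|^2)^{l+1} \mathbf 1_B \notin \mathcal B_i.
	\]
	Dilating and mollifying, we can approximate $\chi_1$ in $C^l$ by elements of $\mathcal R$. Close approximations also lie outside $\mathcal B_i$. Since $l$ and $\varepsilon$ are arbitrary, $\mathcal R \setminus \mathcal B_i$ is dense in $\mathcal R$.

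	By Baire's theorem, $\bigcap_i (\mathcal R \setminus \mathcal B_i)$ is a dense $G_\delta$ set. If $V_1 \neq V_2$ in $\mathcal G$ give the same data for some $\chi$, then \eqref{eq:ext} puts $\chi$ in $\mathcal B_i$ for all large $i$. So the intersection has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:time}]
	Put $M := \norm{f}_{C^s(\overline B)}$ and $N := \lfloor T/4 \rfloor$. For $T_0$ large, Proposition \ref{prop:identity} applies, and \eqref{eq:time} holds for all $\alpha$. Since $f$ vanishes outside $B$, the proposition shows that $f = 0$ on $S$ and that $f$ has integral zero over each chord $y_N y_{N+1}$.

	Fix the plane $\Pi$ of $e$ and $\theta$. For $\alpha \in [0,\pi/2]$, let $F(\vartheta,\alpha)$ be the integral of $f$ over the chord with endpoints $y(\vartheta \pm \alpha)$, that is,
	\[
	F(\vartheta,\alpha) = 2\sin\alpha \int_0^1 f\big( u \, y(\vartheta + \alpha) + (1 - u) \, y(\vartheta - \alpha) \big) \dif u.
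	\]
	The $C^s$ norm of $F$ is at most $CM$. By \eqref{eq:vertices}, $F(\vartheta,\alpha) = 0$ whenever $2N\alpha \equiv \vartheta$ modulo $2\pi$. For fixed $\vartheta$ these zeros have spacing $\pi/N$. Rolle's theorem, applied repeatedly to the real and imaginary parts, gives $|F| \leq C M N^{-s}$.

	By the Fourier slice theorem,	\[
	|\widehat{f|_\Pi}(\xi)| \leq C M N^{-s} \qquad \text{for all } \xi.
	\]
	Since $f = 0$ on $S$, we also have $\norm{f}_{H^1(\Pi)} \leq CM$. Splitting Plancherel's integral at $|\xi| = N^{s/2}$, we obtain
	\[
	\norm{f}_{L^2(\Pi)}^2 \leq C M^2 N^{-s}.
	\]
	Integration over $e$ in cylindrical coordinates about the axis $\R\theta$ completes the proof.
\end{proof}

\end{document}
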